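# Global well-posedness of the quadratic derivative NLS at the scaling-critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $iq_t+\frac1{\sqrt3}q_{xx}+2i\bar q\bar q_x=0$ was known to be globally well-posed in $L^2$, and to obey a priori bounds in $H^s(\mathbb R)$ for $-\frac12<s<0$. We prove a priori bounds and global well-posedness in $H^s$ for all $-\frac12\le s<0$, for data of any size, on both the line and the circle. This includes the scaling-critical space $H^{-1/2}$. We also prove ill-posedness for every $s<-\frac12$ in both geometries.

## 1. Results

We study
$$iq_t+\tfrac1{\sqrt3}q_{xx}+2i\bar q\bar q_x=0\tag{1.1}$$
on $\mathbb R$ and on $\mathbb T=\mathbb R/\mathbb Z$. The scaling $q\mapsto\lambda q(\lambda^2t,\lambda x)$ makes $s=-\frac12$ critical. For real $|k|\ge1$ put
$$\|f\|_{H^s_k}^2=\int(\xi^2+k^2)^s|\hat f(\xi)|^2\,d\xi,$$
with a sum over $\xi\in2\pi\mathbb Z$ on $\mathbb T$. We write $H^\infty=\bigcap_nH^n$.

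### Previous results

Grünrock [G, Theorem 1.1] proved that (1.1) is locally well-posed in $H^s$ for $s\ge0$, and globally well-posed in $L^2$, on $\mathbb R$ and $\mathbb T$. His bilinear estimate [G, Theorem 3.1], applied to the differentiated equation, propagates higher regularity on the $L^2$ time of existence. Thus every $q_0\in H^\infty$ has a unique global solution $\Phi_tq_0\in C^\infty(\mathbb R;H^\infty)$. We call these *smooth solutions*. This is the only result on (1.1) that we use.

Klaus [K] proved a priori $H^s(\mathbb R)$ bounds for Schwartz solutions when $-\frac12<s<0$, and asked whether (1.1) is well-posed at negative regularity. His bounds degenerate as $s\downarrow-\frac12$, because of a logarithmic loss in a Hilbert–Schmidt estimate. To my knowledge, [G] and [K] are the best previous low-regularity results for (1.1).

Harrop-Griffiths [H] and Chen–Shan [CS] recently proved small-data global well-posedness of the related good Boussinesq equation in $H^{-1/2}\times H^{-3/2}$. In terms of the Miura map of [CL], that regularity corresponds to $q\in H^{1/2}$. For cubic NLS, mKdV and Benjamin–Ono, which have the same critical index as (1.1), the theorems of [HKV, KLV] require $s>-\frac12$.

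### New results

Theorems 1 and 2 hold on both $\mathbb R$ and $\mathbb T$.

**Theorem 1 (critical a priori bound).** For $-1<s<0$ and $K\ge1$, every smooth solution satisfies
$$\sup_{t\in\mathbb R}\|q(t)\|_{H^s_K}\le C_s\exp\big(C\|q(0)\|_{H^{-1/2}_K}^2\big)\,\|q(0)\|_{H^s_K}.\tag{1.2}$$

The case $s=-\frac12$, $K=1$ bounds the critical norm for all time in terms of its initial value.

For $s>-\frac12$, the choice $K=(1+\|q(0)\|_{H^s})^{2/(1+2s)}$ gives a bound on the $H^s$ norm with the polynomial factor $(1+\|q(0)\|_{H^s})^{2|s|/(1+2s)}$. This is the factor that the proof in [K] produces, although the exponent is printed there as $|s|/(1+2s)$.

**Theorem 2 (global well-posedness).** Let $-\frac12\le s<0$. The flow $\Phi$ extends uniquely to a jointly continuous map $\mathbb R\times H^s\to H^s$. The extension is a group and obeys (1.2).

Thus, whenever smooth data converge in $H^s$, their solutions converge in $C([-T,T];H^s)$ for every $T$. This is the notion of solution used in [KV, HKV, KLV].

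**Theorem 3 (sharpness).**

(a) There are data in $C_c^\infty(\mathbb R)$ that tend to $0$ in $H^s$ for every $s<-\frac12$, but whose solutions do not tend to $0$ in $\mathcal D'((0,T)\times\mathbb R)$ for any $T>0$.

(b) Let $q_0\in H^\infty(\mathbb T)$ be non-constant and let $\varepsilon>0$ be small. The data $q_0+\varepsilon(2\pi n)^{1/2}e^{2\pi inx}$ tend to $q_0$ in $H^s$ for every $s<-\frac12$. Their solutions do not tend to $\Phi_tq_0$ in $C([0,T];H^\sigma)$ for any $T>0$ and $\sigma\in\mathbb R$.

Together with [G], this shows that **(1.1) is well-posed in $H^s$ if and only if $s\ge-\frac12$**, in both geometries.

### Method

We write the Lax pair in its real modified Boussinesq form (compare [FG, CL]). In this form it has positive solutions, and a Riccati equation replaces the determinant series of [K]. This removes the logarithmic loss. Integration in the spectral parameter is taken from [KVZ, KT], and approximation by commuting flows is due to Killip and Vişan [KV].

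The usual commuting-flow argument estimates the time derivative of the diagonal Green's function. Here that derivative contains the product of $q$ with the exponential of an $H^{1/2}$ function, which is undefined at the endpoint. Our main new step avoids this product. We construct a family of coordinates that are all approximately transported by the same rough velocity, so that the velocity cancels in their Jacobians.

Reparametrization-invariant identities, and discontinuity caused by a translation, appear in work of Jerrard and Smets [JS] on Schrödinger maps. Deducing ill-posedness from a failure of weak continuity follows Molinet [M].

## 2. The Riccati equation

Indices $j$ lie in $\mathbb Z/3$, and a prime denotes $\partial_x$. Let $E=\{v\in\mathbb R^3:\sum v_j=0\}$, let $\Pi$ be the orthogonal projection onto $E$, and let $(Pv)_j=v_{j+1}$.

With $\omega=e^{2\pi i/3}$, identify $q\in\mathbb C$ with $v\in E$ by $v_j=2\operatorname{Re}(\omega^jq)$. Then $|v|^2=6|q|^2$, the map $P$ becomes multiplication by $\omega$, and (1.1) becomes
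$$v_t=X(v):=F(v)',\qquad F_j=\tfrac13(v_{j+1}-v_{j+2})'-v_j^2+\tfrac13|v|^2.\tag{2.1}$$
For $l\in E$ put
$$h(l)=\sum_j(e^{l_j}-1)=\sum_j(e^{l_j}-1-l_j).$$
Since $\max_jl_j\gtrsim|l|$ on $E$, we have $h(l)\gtrsim|l|^2$.

### Two elementary lemmas

The first is a form of Ozawa's inequality [O].

**Lemma 2.1.** For $c\ge0$ and integers $n\ge2$, there is $C=C(n,c)$ such that
$$\int|f|^ne^{c|f|}\le C\|f\|_2^2\,\|f\|_{H^{1/2}}^{n-2}\exp\big(C\|f\|^2_{H^{1/2}}\big).$$

*Proof.* The Hausdorff–Young and Hölder inequalities give $\|f\|_p\le C\sqrt p\,\lambda^{-1/p}\|f\|_{H^{1/2}_\lambda}$ for $p\ge2$ and $\lambda\ge1$. Taking $\lambda=\|f\|_{H^{1/2}}^2/\|f\|_2^2$ yields
$$\|f\|_p^p\le(C\sqrt p)^p\|f\|_2^2\|f\|_{H^{1/2}}^{p-2}.$$
Expand the exponential and sum. ∎

Call a smooth function $\Theta$ on $E^d$ *tame* if it and each of its derivatives grow at most exponentially. Suppose $\Theta(0)=0$ and $\|\mathbf w\|_{H^{1/2}}\lesssim1$. The cyclic sum $\bar\Theta=\sum_j\Theta\circ P^j$ has no linear term, because $1+P+P^2=0$ on $E$. Writing $\bar\Theta^{(2)}$ for its quadratic Taylor term, Lemma 2.1 gives
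$$\|\Theta(\mathbf w)\|_2\lesssim\|\mathbf w\|_2,\qquad \|\bar\Theta(\mathbf w)\|_1\lesssim\|\mathbf w\|_2^2,\qquad \|(\bar\Theta-\bar\Theta^{(2)})(\mathbf w)\|_1\lesssim\|\mathbf w\|_2^2\|\mathbf w\|_{H^{1/2}}.\tag{2.2}$$

**Lemma 2.2.** Let $k\ne0$ and $c_j(x)\ge c>0$. Suppose $z:\mathbb R\to\mathbb R^3$ is locally absolutely continuous, $\Pi z$ is bounded, and
$$\Pi z'=k\,\Pi\big(c_j(z_{j+1}-z_j)\big)_j.$$
Then $\Pi z=0$.

*Proof.* By reflection we may assume $k>0$. Let $D=\max z_j-\min z_j=z_i-z_l$. Almost everywhere,
$$D'=kc_i(z_{i+1}-z_i)-kc_l(z_{l+1}-z_l).$$
Both contributions are nonpositive. If $D>0$, then $l=i+1$ or $i=l+1$, so one of them is at most $-kcD$. Hence $e^{kcx}D$ is nonincreasing. It tends to $0$ at $-\infty$, so $D=0$. ∎

### Positive solutions

We identify vectors with diagonal matrices when convenient. For real $|k|\ge1$ let $U=v+kP$. We seek solutions of $\psi'=U\psi$ of the form $\psi_j=e^{\theta+w_j}$ with $w(x)\in E$. Define
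$$r_j=e^{w_{j+1}-w_j},\qquad \rho=\tfrac13\sum_j(r_j-1),\qquad L_k=\partial_x-k(P-1),\qquad N(w)=\Pi r-(P-1)w.$$
Then $\psi'=U\psi$ is equivalent to
$$v=w'-k\Pi r=L_kw-kN(w),\qquad \theta'=k(1+\rho).\tag{2.3}$$

The symbol of $L_k$ is $i\xi+k(1-\omega)$. Its squared modulus is
$$\Delta_k(\xi)=\xi^2-\sqrt3k\xi+3k^2\approx\xi^2+k^2.$$
Since $\rho=\frac13h((P-1)w)$, we have pointwise
$$|w|^2+|N(w)|\lesssim\rho.\tag{2.4}$$

**Lemma 2.3.** Let $w\in H^1$ solve (2.3). Suppose $v=z'-\iota kl$, where $z\in H^1$ is $E$-valued, $l=(P-1)z$ and $\iota\in\{0,1\}$. Then, with the exponential taken componentwise,
$$\rho+k^{-1}\big(\log|e^{w-z}|\big)'\le Ch(l).$$

*Proof.* The vector $\Psi_j=e^{-z_j}\psi_j$ solves $\Psi_j'=k(e^{l_j}\Psi_{j+1}-\iota l_j\Psi_j)$. Put $u=\Psi/|\Psi|$ and $D=|(P-1)u|$. Then $\sum u_ju_{j+1}=1-D^2/2$ and $u_iu_j=\frac13+O(D)$. Since $\sum l_j=0$,
$$k^{-1}(\log|\Psi|)'=\sum_j\big(e^{l_j}u_ju_{j+1}-\iota l_ju_j^2\big)\le1-\tfrac12D^2+h(l)+CD|l|\le1+Ch(l).$$
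Finally, $\log|\Psi|=\theta+\log|e^{w-z}|$. ∎

**Lemma 2.4.** For each integer $n\ge0$, the map $w\mapsto v$ in (2.3) is a smooth diffeomorphism $H^{n+1}\to H^n$. The quantity $\alpha=\alpha(k;v):=\int\rho$ satisfies
$$\|v\|_{H^{-1}_k}^2\lesssim\alpha+|k|\alpha^2,\qquad \alpha\lesssim\exp\big(C\|v\|^2_{H^{-1/2}_k}\big)\|v\|^2_{H^{-1}_k}.\tag{2.5}$$

*Proof.* Let $w\in H^1$. The first inequality follows from (2.3), (2.4) and $\|f\|_{H^{-1}_k}\lesssim|k|^{-1/2}\|f\|_1$. For the second, integrate Lemma 2.3 with $z=L_k^{-1}v$ and $\iota=1$, and apply Lemma 2.1.

The difference of two preimages of the same $v$ satisfies the hypotheses of Lemma 2.2, so the map is injective. Its derivative is
$$z\mapsto z'-k\Pi\big(r_j(z_{j+1}-z_j)\big)_j.$$
This is a compact perturbation of $L_k$, and it is injective by Lemma 2.2. So the map is a local diffeomorphism.

For surjectivity, fix $v\in L^2$. The set of $\lambda\in[0,1]$ for which $\lambda v$ has a preimage is open and contains $0$. On this set, (2.4) and (2.5) bound $\|w\|_2$ and $\|N(w)\|_1$. The formula $w=L_k^{-1}(\lambda v+kN(w))$ then bounds $w$ in $L^\infty$, and hence in $H^1$. Taking weak limits shows that the set is closed. The same formula gives $w\in H^{n+1}$ when $v\in H^n$. ∎

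We denote the inverse map by $w(k;v)$, or just $w(k)$.

**Corollary 2.5.** Suppose $u,v\in L^2$ and $\alpha(k;u)=\alpha(k;v)$ for almost all $k\ge1$. Then, for $-1<s<0$ and $K\ge1$,
$$\|u\|_{H^s_K}\le C_s\exp\big(C\|v\|^2_{H^{-1/2}_K}\big)\|v\|_{H^s_K}.$$

*Proof.* For $k\ge K$ we have $k\|v\|^2_{H^{-1}_k}\le\|v\|^2_{H^{-1/2}_K}$. Hence (2.5) gives
$$\|u\|^2_{H^{-1}_k}\lesssim\exp\big(C\|v\|^2_{H^{-1/2}_K}\big)\|v\|^2_{H^{-1}_k}.$$
Integrate in $k$, using $\int_K^\infty k^{2s+1}(\xi^2+k^2)^{-1}dk\approx_s(\xi^2+K^2)^s$. ∎

### Rough potentials

Let $B_k=\{v:\|v\|_{H^{-1/2}_k}\le\delta\}$, where $\delta$ is a small absolute constant.

**Lemma 2.6.** For $v\in B_k$, equation (2.3) has a unique solution $w$ in a fixed small ball of $H^{1/2}_k$. It depends Lipschitz continuously on $v$, and it equals $w(k;v)$ when $v\in L^2$. It satisfies
$$\|w\|_{H^{1/2}_k}\lesssim\|v\|_{H^{-1/2}_k},\qquad \|w\|_2\lesssim\|v\|_{H^{-1}_k}\lesssim|k|^{-1/2},\qquad \|w-L_k^{-1}v\|_2\lesssim\|v\|_{H^{-1/2}_k}\|v\|_{H^{-1}_k}.\tag{2.6}$$
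If $v_n\rightharpoonup v$ in $B_k$, then $\Theta(w_n)\to\Theta(w)$ in $L^p_{\rm loc}$ for every tame $\Theta$ and every $p<\infty$. The functional $\alpha(k;\cdot)$ is norm continuous and weakly lower semicontinuous on $B_k$.

*Proof.* We have
$$|N(w)-N(z)|+|\rho(w)-\rho(z)|\lesssim|w-z|\big(|w|e^{2|w|}+|z|e^{2|z|}\big).$$
On the unit ball of $H^{1/2}_k$, Lemma 2.1 gives $\||w|e^{2|w|}\|_4\lesssim|k|^{-1/4}\|w\|_{H^{1/2}_k}$. Therefore
$$\|kL_k^{-1}(N(w)-N(z))\|_{H^{1/2}_k}\lesssim|k|^{1/2}\|N(w)-N(z)\|_2\lesssim\big(\|w\|_{H^{1/2}_k}+\|z\|_{H^{1/2}_k}\big)\|w-z\|_{H^{1/2}_k}.$$
The contraction principle gives existence, uniqueness, Lipschitz dependence and the first bound in (2.6). The other two bounds follow from
$$\|kL_k^{-1}N(w)\|_2\lesssim\|N(w)\|_2\lesssim\|w\|_2\|w\|_{H^{1/2}}.$$
If $v\in L^2$, the equation gives $w\in H^1$, so $w=w(k;v)$.

Now let $v_n\rightharpoonup v$. Every subsequence of $(w_n)$ has a further subsequence converging weakly in $H^{1/2}$ and almost everywhere. By Lemma 2.1, tame functions of it converge in $L^p_{\rm loc}$. The limit therefore solves (2.3), and it equals $w$ by uniqueness. The claims about $\alpha$ follow from the first display of this proof and from $\rho\ge0$. ∎

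The same convergence holds for tame functions of several such solutions.

## 3. Conservation laws and commuting flows

Let $V=a+kbP+k^2cP^2$ with $a,b,c$ diagonal, and suppose that
$$b_j'=(v_j-v_{j+1})b_j+a_{j+1}-a_j,\qquad c_j'=(v_j-v_{j+2})c_j+b_{j+1}-b_j.\tag{3.1}$$
Collecting powers of $P$ gives
$$V'-[U,V]=\operatorname{diag}\big(a_j'-k^3(c_{j+1}-c_j)\big).$$
From (2.1),
$$F_{j+1}-F_j=v_{j+2}'+v_{j+2}(v_{j+1}-v_j).\tag{3.2}$$
So $(a_j,b_j,c_j)=(F_j,v_{j+2},-1)$ satisfies (3.1). The corresponding matrix $V_X$ obeys $V_X'-[U,V_X]=X(v)$.

Next let $\kappa\ge1$. Put $v_j^*=-v_{-j}$ and $\tilde w_j=w_{-j}(-\kappa;v^*)$. The row vector $\chi_j=\psi_{-j}(-\kappa;v^*)$ solves $\chi'=-\chi(v+\kappa P)$. With $\psi=\psi(\kappa;v)$ and $w=w(\kappa;v)$, define
$$G_{il}=\frac{3\psi_i\chi_l}{\chi\psi}=\frac{3e^{w_i+\tilde w_l}}{\sum_je^{w_j+\tilde w_j}},\qquad G=g+\beta P+\gamma P^2,$$
where $g,\beta,\gamma$ are diagonal. Their entries are tame functions of $(w,\tilde w)$, equal to $1$ at the origin. They are covariant under cyclic shifts of the index. The equation $G'=[v+\kappa P,G]$ reads
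$$\begin{aligned}g_j'&=\kappa(\gamma_{j+1}-\gamma_j),\\ \beta_j'&=(v_j-v_{j+1})\beta_j+\kappa(g_{j+1}-g_j),\\ \gamma_j'&=(v_j-v_{j+2})\gamma_j+\kappa(\beta_{j+1}-\beta_j).\end{aligned}\tag{3.3}$$
Hence $(\kappa^2g,\kappa\beta,\gamma)$ satisfies (3.1). For $k\ne\kappa$ define
$$X_\kappa(v)=(\kappa v-\kappa^2g)',\qquad \nu=\frac{\kappa^3}{\kappa^3-k^3},\qquad V_\kappa=\kappa U-\nu\big(\kappa^2g+k\kappa\beta P+k^2\gamma P^2\big).$$
Then $V_\kappa'-[U,V_\kappa]=X_\kappa(v)$.

We normalize $\theta$ by
$$\theta=kx+k\int_{-\infty}^x\rho\quad\text{on }\mathbb R,\qquad \theta=\theta_0(t)+kx+k\int_0^x\rho\quad\text{on }\mathbb T,$$
with $\theta_0(0)=0$. Periodic functions are regarded as functions on $\mathbb R$.

**Lemma 3.1.** Let $v\in C^1_tH^\infty$ be an integral curve of $X$, $X_\kappa$ or $X-X_\kappa$, and let $k\neq\kappa$. Then $\alpha(k;v(t))$ is constant. In the case of $X-X_\kappa$, and for a suitable $\theta_0$ on $\mathbb T$,
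$$\partial_t\log\psi_j(k)=F_j-\kappa v_j+kv_{j+2}r_j+\nu W_j+(\nu-1)Z_j,\tag{3.4}$$
where $r=r(k)$ and
$$\begin{aligned}W_j&=\kappa^2(g_j-1)+k\kappa(\beta_j-1)r_j+k^2(\gamma_j-1)r_jr_{j+1},\\ Z_j&=k\kappa(r_j-1)+k^2(r_jr_{j+1}-1).\end{aligned}$$
For $X$ itself, (3.4) holds with $\kappa=\nu=0$.

*Proof.* Let $V$ be $V_X$, $V_\kappa$ or $V_X-V_\kappa$, respectively. Since $U_t=V'-[U,V]$, the vector $\zeta=\psi_t-V\psi$ solves $\zeta'=U\zeta$. So $z_j=\zeta_j/\psi_j$ solves
$$z_j'=kr_j(z_{j+1}-z_j),$$
and $\Pi z$ is bounded. By Lemma 2.2, $z_j$ is independent of $j$, and hence also of $x$.

Let $\lambda$ be the value of $(V\psi)_j/\psi_j$ at $v=0$. On $\mathbb R$, the limits of $z_j$ at $-\infty$ and $+\infty$ are $-\lambda$ and $k\dot\alpha-\lambda$. Thus $\dot\alpha=0$ and $z_j=-\lambda$. On $\mathbb T$, we have $0=z_j(x+1)-z_j(x)=k\dot\alpha$, and we choose $\dot\theta_0$ so that $z_j=-\lambda$.

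In both cases $\partial_t\log\psi_j=(V\psi)_j/\psi_j-\lambda$. Written out, this is (3.4). ∎

**Proof of Theorem 1.** Combine Lemma 3.1 with Corollary 2.5. ∎

Call $Q\subset H^\infty$ *equicontinuous* if $\sup_{v\in Q}\|v\|_{H^{-1/2}_k}\to0$ as $k\to\infty$. Let $Q^*$ consist of all $u\in H^\infty$ for which $\alpha(\cdot\,;u)=\alpha(\cdot\,;v)$ almost everywhere on $[1,\infty)$ for some $v\in Q$. By Corollary 2.5, $Q^*$ is equicontinuous whenever $Q$ is. We then fix $K\in2^{\mathbb N}$ with $Q^*\subset B_K$.

**Lemma 3.2.** For $\kappa\ge K$, the field $X_\kappa$ generates a global flow $\Phi^\kappa$ on $Q^*$ with the following properties.

(a) If $v_n\in Q^*$ converges weakly in $H^{-1/2}$ and $t_n\to t$, then $\Phi^\kappa_{t_n}v_n$ converges weakly.

(b) For $v\in Q^*$ and $\tau\in\mathbb R$, the curve $u(t)=\Phi^\kappa_{\tau-t}\Phi_tv$ is an integral curve of $X-X_\kappa$ in $Q^*$.

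*Proof.* Let $\mathcal Y(v)=-\kappa^2g'$, so that $\mathcal Y_j=-\kappa^3(\gamma_{j+1}-\gamma_j)$. By Lemma 2.4, $\mathcal Y:H^n\to H^{n+1}$ is smooth for all $n\ge0$. By Lemmas 2.1 and 2.6, $\mathcal Y:B_\kappa\to L^2$ is bounded, Lipschitz and weakly continuous.

Let $\Gamma_t$ be the local flow of $\mathcal Y$ on $L^2$. Its integral equation shows that it preserves $H^\infty$. Put $\Phi_t^\kappa v=(\Gamma_tv)(\cdot+\kappa t)$. By Lemma 3.1, orbits starting in $Q^*$ remain there. As $\mathcal Y$ is bounded in $L^2$ on $Q^*$, these orbits are global.

(a) The curves $t\mapsto\Gamma_tv_n$ are uniformly Lipschitz and lie in the weakly compact set $B_\kappa$. By Arzelà–Ascoli, subsequences converge weakly, locally uniformly in $t$. Each limit solves $\dot u=\mathcal Y(u)$ in $B_\kappa$ with the same initial value. By Gronwall's inequality, the limit is unique.

(b) We first show that $X$ and $\mathcal Y$ commute. Along (2.1), the proof of Lemma 3.1 also applies to $\chi$, after the substitution $j\mapsto-j$. It shows that $\chi_t+\chi V_X$ is a multiple of $\chi$. Hence $G_t=[V_X,G]$, with $V_X$ evaluated at $k=\kappa$. The diagonal part gives
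$$\partial_tg_0=\kappa(v_2\gamma_1-v_1\gamma_0)+\kappa^2(\beta_0-\beta_2).\tag{3.5}$$
On the other hand,
$$(DF(v)g')_0=\tfrac13(g_1-g_2)''+\tfrac23v\cdot g'-2v_0g_0'.$$
Put $\Sigma=\gamma_0(v_2-v_0)+\gamma_1(v_0-v_1)$. By (3.3), the three terms on the right are
$$\kappa^2(\beta_0-\beta_2)+\tfrac\kappa3\big[\Sigma+2\gamma_2(v_2-v_1)\big],\qquad \tfrac{2\kappa}3\big[\Sigma-\gamma_2(v_2-v_1)\big],\qquad -2\kappa v_0(\gamma_1-\gamma_0).$$
Their sum is the right side of (3.5). By cyclic symmetry $Dg(v)X(v)=DF(v)g'$, and therefore $D\mathcal Y\,X=DX\,\mathcal Y$.

It follows that $D\Gamma_\sigma(v)X(v)$ and $X(\Gamma_\sigma v)$ both solve the linear equation $\partial_\sigma\zeta=D\mathcal Y(\Gamma_\sigma v)\zeta$ in $L^2$, with the same initial value. So they coincide. The chain rule and translation invariance now give (b). ∎

## 4. Coordinates with a common velocity

In this section $k,m\ge K$ are powers of two. Either $\kappa=0$, or $\kappa\in3\cdot2^{\mathbb N}$ and $\kappa>K$. We set $X_0=0$. Let $v(t)$, $|t|\le T$, be a smooth integral curve of $X-X_\kappa$ that stays in $B_K$.

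Put $\ell_k=1$ on $\mathbb R$, and $\ell_k=1+\frac12(\alpha(k)+\alpha(-k))$ on $\mathbb T$. This number is independent of time and equals $1+O(1/k)$. Define
$$y_j^k=\frac1{2k\ell_k}\log\frac{\psi_j(k)}{\psi_j(-k)},\qquad p_j^k=\partial_xy_j^k=\frac{r_j(k)+r_j(-k)}{2\ell_k}>0.$$
On $\mathbb T$, the function $y^k_j-x$ is periodic. Note that
$$r_j(k)+r_j(-k)=2\ell_k\,\partial_xy_j^k,\qquad \log\frac{r_j(k)}{r_j(-k)}=2k\ell_k\,(y^k_{j+1}-y^k_j).\tag{4.1}$$
The two left sides determine $r(k)$, hence $w(k)$, and hence $v$.

The right side of (3.4) can be written as
$$(\text{a term independent of }k)+kb_jr_j+R_j(k)$$
in either of two ways:
$$b_j=v_{j+2}+\kappa(\beta_j-1),\qquad R_j=k^2(\gamma_j-1)r_jr_{j+1}+(\nu-1)(W_j+Z_j),\tag{L}$$
$$b_j=v_{j+2},\qquad R_j=\nu W_j+(\nu-1)Z_j.\tag{H}$$
When $\kappa=0$ we use only (H). With either choice,
$$\partial_ty_j^k=b_jp_j^k+S_j^k,\qquad S_j^k=\frac{R_j(k)-R_j(-k)}{2k\ell_k}.$$

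The velocity $b_j$ is as rough as $v$, but it does not depend on $k$. It therefore cancels in the Jacobian
$$J_j^{k,m}:=p_j^m\,\partial_ty_j^k-p_j^k\,\partial_ty_j^m=S_j^kp_j^m-S_j^mp_j^k.\tag{4.2}$$

We use this through the identity
$$\frac d{dt}\int\varphi(Y)\,z\,Y'\,dx=\int\varphi(Y)\,(z_tY'-z'Y_t)\,dx,\tag{4.3}$$
which follows from $\partial_t(\varphi(Y)Y')=\partial_x(\varphi(Y)Y_t)$. It holds over $\mathbb R$ if $\varphi\in C_c^\infty$ and $Y-x$ is bounded. It holds over one period if $\varphi$, $z$ and $Y-x$ are periodic.

**Lemma 4.1.** If $\kappa=0$ or $\kappa>k$, then for all $x$ and all $|t|\le T$,
$$|y_j^k(t,x)-x|\lesssim k^{-1}+T\sup_{|t|\le T}\|v(t)\|^2_{H^{-1/2}_k},$$
with an absolute implicit constant.

*Proof.* Write
$$y_j^k-x=\Big[\frac{\theta(k)-\theta(-k)}{2k\ell_k}-x\Big]+\frac{w_j(k)-w_j(-k)}{2k\ell_k}.$$
By (2.6), the last term has $L^2$ norm $O(k^{-3/2})$. Its derivative is $(\Pi p^k)_j$, which has $L^2$ norm $O(k^{-1/2})$. So this term is $O(1/k)$ uniformly.

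On $\mathbb R$, the bracket equals $\frac12\int_{-\infty}^x(\rho(k)+\rho(-k))=O(1/k)$, and the proof is complete.

On $\mathbb T$, the bracket has oscillation $O(1/k)$ in $x$ and vanishes at $t=x=0$. Define the drift
$$d_k(t)=\tfrac13\sum_j\int_0^1(y_j^k-x)\,dx.$$
Then $y_j^k=x+d_k+O(1/k)$ and $d_k(0)=O(1/k)$. It remains to bound $d_k(t)$.

By (4.3) with $\varphi=1$,
$$\frac d{dt}\,\frac13\sum_j\int_0^1(y_j^m-y_j^{2m})\,p_j^{2m}\,dx=\mathcal J_m:=\frac13\sum_j\int_0^1J_j^{m,2m}\,dx.\tag{4.4}$$
Since $p_j^{2m}$ is positive and has integral one, the quantity being differentiated equals $d_m-d_{2m}+O(1/m)$.

By (4.2), the integrand of $\mathcal J_m$ is a linear combination of finitely many fixed cyclic sums $\bar\Theta$ with $\Theta(0)=0$. Their arguments are $w(\pm m)$, $w(\pm2m)$, $w(\kappa)$ and $\tilde w$. We bound the coefficients in two cases, noting that the ratio of a power of two to $\kappa$ never lies in $(\frac23,\frac43)$.

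- If $2m<\kappa$, use (L). Then $|\nu-1|\lesssim(m/\kappa)^3$, and all coefficients are $O(m)$.
- If $2m>\kappa$, use (H). Then $|\nu|\lesssim(\kappa/m)^3$, so the terms from $W$ have coefficients $O(\kappa^3/m^2)$. The terms from $Z$ have coefficients $O(m)$ and involve only $w(\pm m)$ and $w(\pm2m)$.

Hence (2.2) and (2.6) give
$$|\mathcal J_m|\lesssim m\|v\|^2_{H^{-1}_m}+\mathbf 1_{\{0<\kappa<2m\}}\frac{\kappa^3}{m^2}\|v\|^2_{H^{-1}_\kappa}.\tag{4.5}$$
Summing over powers of two, we obtain $\sum_{m\ge k}|\mathcal J_m|\lesssim\|v\|^2_{H^{-1/2}_k}$.

Next, (H) gives
$$\dot d_m=\tfrac13\sum_j\int_0^1\big(v_{j+2}p_j^m+S_j^m\big)\,dx.\tag{4.6}$$
Since $\sum v_j=0$, the first term is $O(\|v\|_2\|v\|_{H^{-1}_m})$. For $m>\kappa$, the second is bounded by the right side of (4.5). So for each fixed smooth solution, $\dot d_m\to0$ uniformly on $[-T,T]$ as $m\to\infty$. We may therefore telescope (4.4):
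$$d_k(t)-d_k(0)=\int_0^t\sum_{m\ge k}\mathcal J_m\,dt'+O(1/k).\tag{4.7}$$
This proves the lemma. ∎

Let $\operatorname{dist}$ be a metric for the weak topology of $B_K$, which is compact.

**Proposition 4.2.** Let $Q$ be equicontinuous and $T>0$. As $\kappa\to\infty$ in $3\cdot2^{\mathbb N}$,
$$\sup_{v\in Q^*}\ \sup_{|\tau|\le T}\operatorname{dist}(\Phi_\tau v,\Phi^\kappa_\tau v)\to0.$$

*Proof.* Suppose not. By Lemma 3.2(b) and compactness, there are $\kappa_n\to\infty$, times $|\tau_n|\le T$, and integral curves $u_n$ of $X-X_{\kappa_n}$ in $Q^*$ such that
$$u_n(0)\rightharpoonup u^0,\qquad u_n(\tau_n)\rightharpoonup u^1\ne u^0.$$
Form the coordinates above for $u_n$. Fix $\varphi\in C_c^\infty(\mathbb R)$ and a power of two $m>K$, and put
$$I_n(t)=\int_{\mathbb R}\varphi(y_j^m)\,y_j^K\,p_j^m\,dx.$$
By Lemma 4.1 and equicontinuity, $|y_j^m-x|\le\eta_m$ whenever $\kappa_n>m$. Here $\eta_m$ is independent of $n$ and tends to $0$ as $m\to\infty$.

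By (4.3), $\dot I_n=\int\varphi(y_j^m)J_j^{K,m}\,dx$. We estimate this using (4.2) and (L). The functions $r(\pm K)$, $r(\pm m)$, $g$, $\beta$ and $\gamma$ are bounded in every $L^p_{\rm loc}$ with $p<\infty$. Moreover $\|\gamma-1\|_2\lesssim\kappa_n^{-1/2}$ and $|\nu-1|\lesssim_m\kappa_n^{-3}$. Hence
$$|\dot I_n|\lesssim_{m,\varphi}\kappa_n^{-1/2}.$$

Let $\varphi_1$ be a primitive of $\varphi$. Integration by parts gives
$$\Big|I_n-\int\varphi\,y_j^K\,dx\Big|=\Big|\int p_j^K\big(\varphi_1(y_j^m)-\varphi_1(x)\big)\,dx\Big|\lesssim_\varphi\eta_m,$$
because the last integrand is supported in a fixed bounded interval.

Let $n\to\infty$ and then $m\to\infty$. We obtain $y_j^K(\tau_n)-y_j^K(0)\to0$ in distributions. By Lemma 2.6, the left sides of (4.1) with $k=K$ are then the same for $u^0$ and $u^1$. Hence $u^0=u^1$, a contradiction. ∎

## 5. Proof of Theorem 2

**Step 1: definition of the flow.** Call $(v_n)\subset H^\infty$ an *approximation* of $v\in H^{-1/2}$ if it is equicontinuous and $v_n\rightharpoonup v$. Every smooth sequence converging to $v$ in norm is an approximation.

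Let $(v_n)$ be an approximation of $v$, and let $t_n\to t$. By Lemma 3.2(a) and Proposition 4.2, the sequence $\Phi_{t_n}v_n$ is Cauchy for $\operatorname{dist}$. Interlacing two sequences shows that its weak limit depends only on $(t,v)$. Call this limit $\Phi_tv$.

This definition extends the smooth flow. Since $(\Phi_tv_n)$ is an approximation of $\Phi_tv$, the group law holds.

**Step 2: conservation.** Choose smooth $v_n\to v$ in $H^{-1/2}$. By Lemmas 2.6 and 3.1, for all sufficiently large $k$,
$$\alpha(k;\Phi_tv)\le\liminf_n\alpha(k;\Phi_tv_n)=\lim_n\alpha(k;v_n)=\alpha(k;v).$$
Apply the same inequality to the datum $\Phi_tv$ and the time $-t$. It follows that $\alpha(k;\Phi_tv)=\alpha(k;v)$ for all sufficiently large $k$.

**Step 3: strong convergence.** Let smooth $v_n\to v$ in $H^s$ and let $t_n\to t$. Put $u_n=\Phi_{t_n}v_n$ and $u=\Phi_tv$, and fix a large $k$.

The nonnegative densities $\rho(k;u_n)$ converge to $\rho(k;u)$ in $L^1_{\rm loc}$. By Step 2, their integrals converge to $\int\rho(k;u)$. So they are tight. By (2.4) and Lemma 2.6, $w(k;u_n)\to w(k;u)$ in $L^2$ and $N(w(k;u_n))\to N(w(k;u))$ in $L^1$. Equation (2.3) now gives $u_n\to u$ in $H^{-1}$.

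By Theorem 1, $\sup_n\|u_n\|_{H^s_\lambda}\to0$ as $\lambda\to\infty$. The high-frequency tails are thus uniformly small in $H^s$, and $u_n\to u$ in $H^s$.

**Step 4: joint continuity.** Let $(t_n,v_n)\to(t,v)$ in $\mathbb R\times H^s$. By Step 3, we can choose smooth $\tilde v_n$ with
$$\|\tilde v_n-v_n\|_{H^s}+\|\Phi_{t_n}\tilde v_n-\Phi_{t_n}v_n\|_{H^s}<1/n.$$
Applying Step 3 to $(\tilde v_n)$ gives $\Phi_{t_n}v_n\to\Phi_tv$. Uniqueness of the extension and the bound (1.2) follow by density. ∎

## 6. Proof of Theorem 3

### 6.1 The line

**The data.** Fix $f\in C_c^\infty(\mathbb R)$ with $0\le f\le1$ and $f=1$ on $[0,1]$. Define an $E$-valued function $\phi_n(0)$ by
$$(P-1)\phi_n(0,x)=\lambda_nf(nx)\,(2,-1,-1),$$
where $\lambda_n>0$ is chosen so that $\int(e^{2\lambda_nf(nx)}-1)\,dx=1$. Then $\lambda_n\le\log(1+n)$. For $s<-\frac12$, the data $v_n(0)=\phi_n(0)'$ satisfy
$$\|v_n(0)\|_{H^s}\lesssim\lambda_n\,n^{\max(s+1,0)-1/2}\to0.$$

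Fix $T>0$ and drop the index $n$. Constants may depend on $T$, but not on $n$. Put
$$\phi(t)=\phi(0)+\int_0^tF(v)\,dt'\in H^\infty,\qquad l=(P-1)\phi,\qquad m_j=e^{l_j}.$$
Then $\phi'=v$ and $m_0m_1m_2=1$. By (3.2),
$$\partial_tm_j=(v_{j+2}m_j)'.$$
In particular, $\int h(l)\,dx$ is conserved. It equals $1+O(1/n)$.

**A space-time bound.** Apply Lemma 2.3 with $z=\phi$, $\iota=0$ and $k=\pm1$. Integrating over $\mathbb R$ gives $\alpha(\pm1)\lesssim1$. Integrating from $-\infty$ when $k=1$, and from $+\infty$ when $k=-1$, gives $|e^{w-\phi}|\lesssim1$. Since $w-\phi\in E$, it follows that $|w(\pm1)-\phi|\lesssim1$.

Consequently $r_j^\pm:=r_j(\pm1)\approx m_j$. Also, for $0\le t\le T$,
$$Y^\pm:=\pm\big(\log\psi_j(\pm1)-\phi_j-t\big)=x+O(1).$$
By (3.4) with $\kappa=0$,
$$\partial_xY^\pm=r_j^\pm,\qquad \partial_tY^\pm=v_{j+2}r_j^\pm\mp r_j^\pm r_{j+1}^\pm.$$
Hence (4.3) gives
$$\frac d{dt}\int\varphi(Y^+)(Y^--Y^+)\,\partial_xY^+\,dx=\int\varphi(Y^+)\,r_j^+r_j^-\,(r_{j+1}^++r_{j+1}^-)\,dx.$$
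The integral on the left is $O(\|\varphi\|_1)$. Therefore $\int_0^T\int_{|x|\le R}m_j^2m_{j+1}\lesssim R$ for $R\ge1$.

The symmetry $\phi_j(t)\mapsto-\phi_{-j}(T-t)$ reverses the cyclic order of the $m_j$. Thus
$$\int_0^T\!\!\int_{|x|\le R}\ \sum_{i\ne j}m_i^2m_j\,dx\,dt\lesssim R.\tag{6.1}$$
Since $2m_j^{3/2}\le m_j^2(m_{j+1}+m_{j+2})$, the $m_j$ are locally uniformly integrable on $[0,T]\times\mathbb R$.

**A localized charge.** Let $Y=x+\frac13\int_{-\infty}^xh(l)=x+O(1)$. Then $Y'=\frac13\sum m_j$ and $Y_t=\frac13\sum v_{j+2}m_j$. It follows that
$$3m_0(Y_t-v_2Y')=(m_0m_2-m_0m_1)',$$
and so
$$\frac d{dt}\int\varphi(Y)\,m_0\,dx=\frac13\int\varphi''(Y)\,Y'\,m_0(m_1-m_2)\,dx.$$
Take $\varphi=\varphi_R$, a standard cutoff equal to $1$ on $[-R,R]$ and supported in $[-2R,2R]$, with $R$ large. By (6.1), the time integral of the right side is $O(1/R)$.

Now $2m_0-m_1-m_2=3(m_0-Y')$, and $\int\varphi_R(Y)Y'\,dx$ is constant in time. Evaluating at $t=0$, we get
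$$\int\varphi_R(Y)\,(2m_0-m_1-m_2)\,dx=2+O(1/R)+O(1/n).$$
Since $|m_i-m_j|\lesssim|l|+h(l)$ and $\|l\|_2\lesssim1$, replacing $\varphi_R(Y)$ by $\varphi_R(x)$ costs $O(R^{-1/2})$. Hence
$$\int_0^T\!\!\int\varphi_R(x)\,(2m_0-m_1-m_2)\,dx\,dt=2T+O(R^{-1/2})+O(1/n).\tag{6.2}$$

**Conclusion.** Suppose $v_n\to0$ in $\mathcal D'((0,T)\times\mathbb R)$. The functions $l$ are bounded in $L^2((0,T)\times\mathbb R)$, and $l'\to0$ in distributions. So $l\rightharpoonup0$.

Put $h_j=m_j-1-l_j\ge0$. Then
$$2m_0-m_1-m_2=2h(l)-3(h_1+h_2)+3l_0.$$
With (6.2) and $\int h(l)\,dx\to1$, this gives
$$\limsup_n\int_0^T\!\!\int\varphi_R\,(h_1+h_2)\,dx\,dt\lesssim R^{-1/2}.$$
As $R$ is arbitrary, $h_1,h_2\to0$ in $L^1_{\rm loc}$. So $l_1$, $l_2$ and $l_0=-l_1-l_2$ tend to $0$ locally in measure. By uniform integrability, $m_j\to1$ in $L^1_{\rm loc}([0,T]\times\mathbb R)$. This contradicts (6.2) for large $R$. ∎

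### 6.2 The circle

Let $v$ be the solution with datum $q_0$, and let $v_n$ be the perturbed solutions. Suppose $v_n\to v$ in $C([0,T];H^\sigma)$.

By Theorem 1, there is a power of two $K$ such that all these solutions have $H^{-1/2}_K$ norm $O(\varepsilon)$ for all time. Hence they lie in $B_K$, and $v_n(t)\rightharpoonup v(t)$ uniformly on $[0,T]$.

We use Section 4 with $\kappa=0$. A subscript $n$ marks quantities associated with $v_n$, and $o(1)$ refers to $n\to\infty$ with $m$ fixed. Put $\sigma_n=d_{m,n}-d_m$. We compute $\sigma_n(T)-\sigma_n(0)$ in two ways.

**First computation.** By (4.1) and the assumption on $q_0$, some $y_j^K(0,x)-x$ is non-constant. After decreasing $T$, there is an integer $a\ne0$ such that
$$\int_0^1e^{2\pi iax}(y_j^K-x)\,dx\ne0\quad\text{for all }t\in[0,T].$$
By Lemma 4.1 and (2.6), this integral is the uniform limit as $m\to\infty$ of
$$I(t)=\int_0^1e^{2\pi iay_j^m}(y_j^K-y_j^m)\,p_j^m\,dx.$$
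So for all large $m$, the function $I$ does not vanish on $[0,T]$. By (4.3), $\dot I=\int_0^1e^{2\pi iay_j^m}J_j^{K,m}\,dx$.

By Lemma 2.6, $p_{j,n}^k\to p_j^k$ and $J_{j,n}^{K,m}\to J_j^{K,m}$ in $C_tL^2$. Likewise $y_{j,n}^k-d_{k,n}\to y_j^k-d_k$ uniformly. Adding a constant to the factor $y^K_j-y^m_j$ does not change $I$. Therefore, uniformly on $[0,T]$,
$$I_n=e^{2\pi ia\sigma_n}(I+o(1)),\qquad \dot I_n=e^{2\pi ia\sigma_n}(\dot I+o(1)).$$
It follows that $\frac d{dt}\log(I_n/I)\to0$ uniformly. Since $2\pi ia\sigma_n+o(1)$ is a continuous branch of $\log(I_n/I)$, we obtain
$$\sigma_n(T)-\sigma_n(0)\to0.\tag{6.3}$$

**Second computation.** We expand (4.7) to second order in $q$. A superscript $(2)$ denotes the quadratic part of a functional.

Let $M_k(v)$ be the functional $\dot d_k$ given by (4.6), and put $A_\pm=(P-1)L_{\pm k}^{-1}v$. Using $r_jr_{j+1}=1/r_{j+2}$, we find
$$M_k^{(2)}=\tfrac16\langle P^2v,A_++A_-\rangle-\tfrac k{12}\big(\|A_+\|_2^2-\|A_-\|_2^2\big)=-\sqrt3\sum_\xi\xi\Big(\frac1{\Delta_k}+\frac1{\Delta_{-k}}\Big)|\hat q(\xi)|^2.$$

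The quantity differentiated in (4.4), with $m=k$, has the form $d_k-d_{2k}+C_k(v)$. Here $C_k$ is a smooth functional on $L^2$, invariant under translations and under $q\mapsto\omega q$. So $C_k$ has no linear part, and its quadratic part has the form $\sum c(\xi)|\hat q(\xi)|^2$. Such a form is conserved by the linear flow. Taking quadratic parts in (4.4) therefore gives
$$\mathcal J_k^{(2)}=M_k^{(2)}-M_{2k}^{(2)}.$$
By (2.2) and (2.6), $\mathcal J_k=\mathcal J_k^{(2)}+O(\varepsilon k\|v\|^2_{H^{-1}_k})$. Summing over powers of two,
$$\sum_{k\ge m}\mathcal J_k=M_m^{(2)}+O(\varepsilon^3).\tag{6.4}$$

In the same way, $\alpha(k)=3\sum_\xi|\hat q(\xi)|^2/\Delta_k+O(\varepsilon\|v\|^2_{H^{-1}_k})$. Hence
$$\int_m^\infty\big(\alpha(k)-\alpha(-k)\big)\,dk=3\sum_\xi|\hat q(\xi)|^2\int_m^\infty\Big(\frac1{\Delta_k}-\frac1{\Delta_{-k}}\Big)dk+O(\varepsilon^3).\tag{6.5}$$

As $|\xi|\to\infty$, the symbol in (6.4) is $-2\sqrt3/\xi+O_m(\xi^{-2})$. The symbol in (6.5) is $c_0/\xi+O_m(\xi^{-2})$, with an absolute constant $c_0>0$. Quadratic forms with symbol $O((1+\xi^2)^{-1})$ are weakly continuous on bounded subsets of $H^{-1/2}(\mathbb T)$.

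Put $\Lambda(q)=\sum_{\xi\ne0}|\hat q(\xi)|^2/\xi$. Initially $\Lambda(q_n)-\Lambda(q)=\varepsilon^2+o(1)$. The left side of (6.5) is conserved, so uniformly on $[0,T]$,
$$\Lambda(q_n(t))-\Lambda(q(t))=\varepsilon^2+O(\varepsilon^3)+o(1).$$
Inserting this into (6.4) and (4.7) gives
$$\sigma_n(T)-\sigma_n(0)=-2\sqrt3\,\varepsilon^2T+O(\varepsilon^3T)+O(1/m)+o(1),$$
with absolute constants. For small $\varepsilon$ and then large $m$, this contradicts (6.3). ∎
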